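# Homology manifolds from Poincaré duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an oriented finite Poincaré complex of dimension $n\ge7$ with vanishing periodic total surgery obstruction is homotopy equivalent to a closed ANR homology manifold. No reduction of the Spivak fibration is assumed. It follows that some homology manifolds have no euclidean normal bundle, and that Davis's realization question over $\mathbb Z$ has a positive answer for orientable Farrell–Jones groups in these dimensions. A version over every subring of $\mathbb Q$ answers Fowler's acyclic variant for the corresponding torsion-free groups, with homology manifolds in the sense of Wilder and Borel.

## 1. Introduction

### Previous results

Davis [D] asked whether every torsion-free, finitely presented Poincaré duality group over a ring $R$ is the fundamental group of a closed aspherical $R$-homology manifold. Fowler [F] showed that the answer is no for ANR homology manifolds over $\mathbb Q$. He asked whether one can at least find a closed $R$-homology manifold with $R$-acyclic universal cover. Both questions are cases of one problem: when does Poincaré duality come from a homology manifold?

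Over $\mathbb Z$, the expected answer was stated by Bryant, Ferry, Mio and Weinberger [BFMW]: in dimensions $n\ge6$ it suffices that the periodic total surgery obstruction vanish. Bartels, Lück and Weinberger [BLW] applied this to Poincaré duality groups satisfying the Farrell–Jones conjectures.

The construction in [BFMW], however, starts from a degree one normal map from a manifold. Its 2024 erratum restricts the theorem, and hence this application, to complexes whose Spivak fibration reduces to a euclidean bundle. Hebestreit, Land, Weiss and Winges [HLWW] showed that this extra hypothesis is automatic for $n\le6$ but not in general. Their examples imply that either the unrestricted existence theorem or the Ferry–Pedersen reduction theorem [FP, Theorem 16.6] is false. They expected the latter but left the question open; see also [LV].

For manifolds, as opposed to homology manifolds, a counterexample to the realization of Poincaré duality groups has been announced in dimension four [O]. I know of no earlier general existence theorem for $R\ne\mathbb Z$.

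### New results

Throughout, $R$ is a subring of $\mathbb Q$ and $\pi$ denotes the fundamental group. Cohomology of compacta is Čech cohomology.

An *$R$-Poincaré complex* is a finite connected complex $X$ with a class $[X]\in H_n(X;R)$ that induces Poincaré duality for all $R\pi$-modules. In particular, it is oriented. An *$R$-equivalence* is a map inducing isomorphisms on $\pi_1$ and on cohomology with coefficients in every $R\pi$-module.

A *closed oriented $R$-homology $n$-manifold* is a finite-dimensional compact metric space $Z$ with a homomorphism $\mathrm{ev}\colon H^n(Z;R)\to R$ such that:

* **(M1)** The induced map $\mathrm{ev}\colon H^n_c(V;R)\to R$ is onto for every nonempty open $V$.
* **(M2)** Every open neighbourhood $U$ of a point contains an open neighbourhood $V$ for which $H^j_c(V;R)\to H^j_c(U;R)$ is zero if $j\ne n$ and kills $\ker(\mathrm{ev})$ if $j=n$.

These are the orientable generalized manifolds of Wilder and Borel [Br, §V.16]. If $Z$ is an ANR, the conditions give $H_*(Z,Z-z;R)\cong H_*(\mathbb R^n,\mathbb R^n-0;R)$ for all $z$.

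The periodic total surgery obstruction $\bar s_R(X)$ is recalled in §2.3.

**Theorem A.** *Let $X$ be an $R$-Poincaré complex of dimension $n\ge7$ with $\bar s_R(X)=0$. Then there are a connected, locally $1$-connected, closed oriented $R$-homology $n$-manifold $Z$ and an $R$-equivalence $Z\to X$. If $R=\mathbb Z$, then $Z$ is an ANR and $Z\to X$ is a homotopy equivalence.*

**Corollary B.** *Let $\Gamma$ be a torsion-free, finitely presented, orientable Poincaré duality group over $R$ of dimension $n\ge7$. Assume the $K$- and $L$-theoretic Farrell–Jones conjectures for $R\Gamma$. Then $\Gamma$ is the fundamental group of a locally $1$-connected closed $R$-homology $n$-manifold with $R$-acyclic universal cover. For $R=\mathbb Z$ this is a closed aspherical ANR homology manifold.*

The Farrell–Jones hypothesis holds, for example, for all hyperbolic groups and all CAT(0) groups [Lü].

**Corollary C.** *There are closed simply connected ANR homology manifolds whose Spivak fibration has no euclidean reduction, and which receive no degree one map from a closed topological manifold. In particular, [FP, Theorem 16.6] is false.*

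For $R\neq\mathbb Z$ we do not prove that $Z$ is an ANR. We also do not treat the nonorientable case, the disjoint disks property, or resolvability.

### Method

As in [BFMW], $Z$ is a limit of polyhedra with better and better control. The difference is that we never construct a well controlled Poincaré *space*, and so need no normal map. We construct only a polyhedron whose chains split as a controlled Poincaré complex plus an error term above the middle dimension (§3). Algebraic surgery then ensures that the next map in the tower kills the error term (§4).

The use of Tate cohomology is inspired by Weiss's visible $L$-theory [We], and the passage from stable classes to sections by Klein and Williams [KW]. Lemma 4.2 is a controlled form of the $\pi$–$\pi$ argument of Wall and Ranicki.

## 2. Preliminaries

Put $k=\lfloor n/2\rfloor$, $l=n-k$, $c=l-1$ and $G=\mathbb Z/2$. Since $n\ge7$,
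$$n\le 2c+2\le 3c,\qquad c+2\le 2c-1. \tag{1}$$

### 2.1 Controlled complexes

A *complex over* a compact polyhedron $W$ is a finitely generated based free $R$-complex whose basis elements, called *cells*, have positions in $W$. A homomorphism, or an element of a tensor product, has *radius* $\le\delta$ if it involves only pairs of cells at distance $\le\delta$. A map $f$ of polyhedra pushes complexes forward by moving positions; we write $f_*$.

Data are *$\delta$-small* if their radius is at most $\omega(\delta)$, where $\omega$ depends only on $W$ and $n$, and $\omega(\delta)\to0$ as $\delta\to0$. The function $\omega$ may be enlarged finitely often in a proof. For an equivalence, the data include an inverse and both homotopies. All statements concern sufficiently small values of the parameter.

Cones, duals and the constructions of algebraic surgery use boundedly many compositions, so they preserve smallness [RY]. Formally, sequences of complexes and maps with radius tending to zero, modulo such homotopies, form a triangulated category with duality.

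A small complex lifts to the universal cover and gives an $R\pi$-complex, its *assembly*. The word *globally* means "after assembly".

Write $A\ge a$ if $A$ is equivalent, through small data, to a complex with cells only in degrees $\ge a$. Define $A\le b$ similarly. We use the following standard facts, the first two of which come from the usual folding argument.

* $A\ge a$ if and only if there is a small $h$ with $dh+hd=1$ in degrees $<a$, and dually for $A\le b$. Both conditions pass to summands and extensions.
* If $a\le A\le b$ and $a<b$, then $A$ is equivalent to a complex with cells only in degrees $a,\dots,b$.
* If $A\le b$ and $B\ge b+1$, every map $A\to B$ is null-homotopic.

The same facts hold for finite free $R\pi$-complexes.

### 2.2 Algebraic surgery

We follow [R1]. Write $A^\vee=A^{n-*}$. An $n$-dimensional symmetric structure on $E$ is an $n$-cycle in $(E\otimes E)^{hG}$. A quadratic structure is an $n$-cycle in $\mathrm{Quad}(E)=(E\otimes E)_{hG}$, where
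$$\mathrm{Quad}(E)_j=\bigoplus_{s\ge0}(E\otimes E)_{j-s}.$$

Either structure gives a duality map $\phi_E\colon E^\vee\to E$, self-adjoint up to homotopy. The complex is *Poincaré* if $\phi_E$ is an equivalence. In general the fibre $\partial E$ of $\phi_E$ is an $(n-1)$-dimensional Poincaré complex, and $\partial E\to E^\vee$ is a Poincaré pair. Every Poincaré pair arises in this way.

*Surgery data* on a quadratic complex $(E,\psi)$ consist of a chain map $g\colon E\to T$ and a chain $\chi\in\mathrm{Quad}(T)_{n+1}$ with $d\chi=g_*\psi$. They determine a map $T^\vee\to N:=\mathrm{fib}(g)$. The effect of the surgery is a quadratic complex
$$E'=\mathrm{cone}(T^\vee\to N),\qquad E'_j=E_j\oplus T_{j+1}\oplus T^{n+1-j}. \tag{2}$$
There is an equivalence of quadratic complexes $\partial E'\simeq\partial E$, under which
$$N\to E\to\Sigma\partial E\quad\text{and}\quad N\to E'\to\Sigma\partial E'\quad\text{agree.} \tag{3}$$
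Indeed, both suspended boundaries are the cone of $\mathrm{fib}(g\phi_E)\to N$.

If $E$ is Poincaré, then $E'$ is cobordant to $E$. In that case $(g,\chi)$ is a null-cobordism exactly when $T^\vee\to N$ is an equivalence.

Taking $T=E/E_{\le l}$ and $\chi=0$ gives $E'\le l$. We call this *surgery to the middle dimension*. For an $(n+1)$-dimensional complex the corresponding bound is $k+1$.

### 2.3 The obstruction

Let $X$ be a triangulated $R$-Poincaré complex. Let $C$ be the chain complex of its barycentric subdivision, with the symmetric structure given by the diagonal of $[X]$. It is a complex in Ranicki's category of $(R,X)$-modules [R2, §§4, 5, 9]. Its boundary $D=\partial C$ is locally Poincaré and globally contractible.

The symmetric structure on $D$ has a unique quadratic refinement up to homology. To see this, recall that the local tensor square of $D$ is equivalent to the subcomplex
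$$\bigoplus_{\lambda\cap\mu\ne\emptyset}D(\lambda)\otimes D(\mu)\ \subset\ D\otimes_RD .$$
The larger complex is acyclic, and the quotient is a bounded complex of induced $G$-modules. So the Tate cohomology of the subcomplex vanishes. The same argument applies to globally contractible cobordisms.

Thus $D$ defines an element $\bar s_R(X)$ of the cobordism group $\mathcal S_n(X;R)$ of $(n-1)$-dimensional quadratic complexes that are locally Poincaré and globally contractible. There is a natural exact sequence [R2, §14]
$$H_n(X;\mathbb L(R))\to L_n(R\pi)\to\mathcal S_n(X;R)\to H_{n-1}(X;\mathbb L(R))\to L_{n-1}(R\pi), \tag{4}$$
with periodic, free $L$-theory. For $R=\mathbb Z$, the class $\bar s_R(X)$ is the usual periodic total surgery obstruction [R2, §§17, 25].

A degree one $R$-equivalence $X\to X'$ sends $\bar s_R(X)$ to $\bar s_R(X')$, because its mapping cylinder supplies the required cobordism. In particular, vanishing does not depend on the triangulation.

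### 2.4 Two quoted theorems

**Squeezing** [PY, §§2, 5]. *For a compact polyhedron $W$ there are $\varepsilon_0,\kappa>0$, depending also on $n$, with the following property. An $n$-dimensional quadratic Poincaré complex over $W$ of radius $\varepsilon\le\varepsilon_0$ is cobordant, with radius $\kappa\varepsilon$, to complexes of arbitrarily small radius. Moreover, a finite chain of cobordisms of radius $\varepsilon$ can be replaced by one of radius $100\varepsilon$.*

A surjection $f$ of compact polyhedra is $UV^r$ if $f^{-1}(U)\to U$ is $(r+1)$-connected for every open $U$. Maps of $(r+1)$-complexes then lift through $f$ with arbitrarily small error, relative to a given lift on a subcomplex. A surjection whose fibres are simply connected polyhedra is $UV^1$. See [La] for these facts.

**Bestvina–Walsh theorem** (see [BFM]). *An $(r+1)$-connected map from a compact connected $m$-manifold, possibly with boundary, to a compact polyhedron is homotopic to a $UV^r$ map if $m\ge2r+3$.*

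### 2.5 Stages, models and fillings

Fix $X$ as in Theorem A, and put $m=2\max(\dim X,n)+1$. A *stage* is a compact PL $m$-manifold $W$ with boundary such that:

* $W$ is homotopy equivalent to a finite complex of dimension $<m/2$;
* $W$ is an $n$-dimensional $R$-Poincaré complex with $\bar s_R(W)=0$.

For example, a regular neighbourhood of $X$ in $\mathbb R^m$ is a stage.

Let $C$ be the symmetric complex of a triangulation of a stage $W$ of mesh $\le\delta$. A *$\delta$-model* is a symmetric Poincaré complex $P$ with a structure-preserving map $u\colon P\to C$, with all data of radius $\le\delta$, such that:

* $P=C\oplus K$ as a based graded module, and $u$ is the projection;
* the subcomplex $K$ has cells only in degrees $c,\dots,m$ and is globally contractible.

The augmentation of $C$ induces an augmentation of $P$.

A *filling* of $C$ is a quadratic complex $E$ with an equivalence of symmetric complexes $\partial E\simeq-\partial C$. Put $D=\partial C$ and $K=E^\vee$. The union $P=C^\vee\cup_DK$ is then a symmetric Poincaré complex. It fits into a triangle
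$$P\xrightarrow{\,u\,}C\longrightarrow\Sigma K, \tag{5}$$
where $u$ preserves the structures and the second map is the composite $C\to\Sigma D\to\Sigma K$.

If $E\le k+1$, then $K\ge c$, and the triangle $D\to K\to E$ gives $K\le m$. Hence *a small, globally contractible filling $E\le k+1$ gives a small model.*

**Lemma 2.1.** *A stage has arbitrarily fine triangulations with arbitrarily small fillings $E\le l$ whose assembly is zero in $L_n(R\pi)$.*

*Proof.* For any triangulation, $D$ has a globally contractible quadratic null-cobordism in $(R,W)$-modules. Place each generator indexed by a simplex $\sigma$ at the barycentre of $\sigma$. Ranicki's dual of this generator is the cochain complex of $\sigma$, which is naturally equivalent, within $\sigma$, to the ordinary dual.

So the null-cobordism is a Poincaré pair of radius at most a constant times the mesh. It defines a globally contractible filling. Now perform surgery to the middle dimension. ∎

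**Lemma 2.2.** *Let $s\colon V\to Y$ be a map of connected complexes inducing an isomorphism on $\pi_1$. Suppose $x\in\pi_j(s)$, with $j\ge2$, is killed by an integer $b\in R^\times$. Then one can kill $x$ by extending $s$ over a complex $V\cup e^j\cup e^{j+1}$ in which $V$ is included by an $R$-equivalence.*

*Proof.* Attach $e^j$ along $x$. By the exact sequence of the triple, $b[e^j]$ comes from $\pi_{j+1}(Y,V\cup e^j)$. Attach $e^{j+1}$ along a preimage. The relative chain complex is $\mathbb Z\pi\xrightarrow{b}\mathbb Z\pi$. ∎

## 3. Realizing a model by a map

**Proposition 3.1.** *Let $u\colon P\to C$ be an $\varepsilon$-model on a stage $W$. There are a stage $W'$ and a $UV^1$ map $f\colon W'\to W$ which is a degree one $R$-equivalence and has a homotopy section, with the following property. For the complex $C'$ of any sufficiently fine triangulation of $W'$, there is a chain map $a\colon f_*C'\to P$ such that*

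1. *$a$ preserves augmentations;*
2. *$a\,\phi_{C'}\,a^\vee\simeq\phi_P$;*
3. *the fibre $F$ of $a$ satisfies $F\ge l+1$.*

*All these data are $\varepsilon$-small over $W$.*

By property 1 and acyclic carriers, $ua$ is a chain approximation to $f$. Hence $a$ is a global equivalence, and $F$ is globally contractible.

### Step 1. A space built from $P$

Choose a triangulation $\mathcal T$ of $W$, with barycentric coordinates $t_v$. Take it coarse enough that $\varepsilon$ is negligible at the scale of $\mathcal T$. Its mesh can still tend to zero with $\varepsilon$, and so is $\varepsilon$-small.

Put $V_v=\{t_v\ge1/(m+3)\}$. The interiors of these sets cover $W$. For a simplex $\sigma$, the intersection $V_\sigma=\bigcap_{v\in\sigma}V_v$ is star-shaped about the barycentre of $\sigma$. After subdividing the triangulation underlying $C$ and pulling back $P$, we may assume that each $V_v$ is a subcomplex.

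Let $K(v)$ be the largest based subcomplex of $K$ lying in the open star of $v$. Since $K$ has bounded length, our choice of $\mathcal T$ ensures that:

* $P(v)=C(V_v)\oplus K(v)$ is a subcomplex of $P$;
* every cell, and every pair of cells occurring in the symmetric structure, lies in some $P(v)$.

Put $P(\sigma)=\bigcap_{v\in\sigma}P(v)$, and define $K(\sigma)$ likewise. These are diagrams on the poset of simplices of $\mathcal T$ under reverse inclusion. The nerve of this poset is $W$.

Let $P\boxtimes P=\sum_vP(v)\otimes P(v)\subset P\otimes P$. All its elements are $\varepsilon$-small. The vertices $v$ for which $P(v)$ contains a given cell, or a given pair of cells, span a simplex if there are any. Therefore
$$\operatorname{hocolim}K(\sigma)\simeq K,\qquad \operatorname{hocolim}P(\sigma)\otimes P(\sigma)\simeq P\boxtimes P. \tag{6}$$
The first equivalence also holds after assembly.

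Let $Y(\sigma)$ be the simplicial set of elements of augmentation $1$ in the simplicial module corresponding to $P(\sigma)$ under Dold–Kan. Since $V_\sigma$ is contractible, the fibre of the augmentation $P(\sigma)\to R$ is naturally equivalent to $K(\sigma)$. So a choice of base point gives $Y(\sigma)\simeq\Omega^\infty K(\sigma)$, which is $(c-1)$-connected.

Form the Bousfield–Kan homotopy colimit and its projection
$$q\colon Y=\operatorname{hocolim}Y(\sigma)\longrightarrow W .$$
Linear extension gives an augmentation-preserving chain map $\alpha\colon C(Y;R)\to P$. Let $Y_\sigma\simeq Y(\sigma)$ be the part of $Y$ over the subposet $\{\tau\supseteq\sigma\}$. Then $\alpha$ sends $C(Y_\sigma;R)$ into $P(\sigma)$. Consequently $(\alpha\otimes\alpha)\Delta$ takes values in $P\boxtimes P$, where $\Delta$ is the Alexander–Whitney diagonal.

### Step 2. A section with the prescribed duality

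**Lemma 3.2.** *The map $q$ is $2c$-connected. It has a homotopy section $s$ such that $(\alpha\otimes\alpha)\Delta s_*[W]=\phi_P$ in $H_n(P\boxtimes P)$.*

*Proof.* We regard chain complexes as spectra. The symbol $\otimes$ is the tensor product over $R$, and $\wedge$ is the smash product. Limits and colimits are homotopy limits and colimits.

**(a) The Spivak fibration.** Let $\nu$ be the $R$-localized dualizing spectrum of $W$ [K]. It is a local system of spectra with a natural equivalence
$$\mathrm{Sec}(W;\mathcal E)\simeq\operatorname{colim}_W(\mathcal E\wedge\nu) \tag{7}$$
for local systems $\mathcal E$ of $R$-local spectra, where $\mathrm{Sec}$ denotes the spectrum of sections.

Poincaré duality identifies $\nu\wedge R$ with the constant system $\Sigma^{-n}R$. The fibres of $\nu$ are bounded below, so they are $R$-local $(-n)$-spheres. The section $1$ corresponds to a class $\rho\in\pi_0\operatorname{colim}\nu$ with Hurewicz image $[W]$. For $R=\mathbb Z$, these are the Spivak fibration and its collapse map.

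For a diagram $\mathcal F$ of spectra on our poset, put
$$\textstyle\int\mathcal F=\operatorname{colim}_\sigma\mathcal F(\sigma)\wedge\nu_\sigma .$$
This operation lowers connectivity by at most $n$. On diagrams of $R$-complexes it is $\Sigma^{-n}\operatorname{colim}$.

Let $\Lambda$ be an exact functor from $R$-complexes to $R$-local spectra. It commutes with finite colimits and with smashing with $R$-local spheres. Since $K$ is acyclic, (6) gives
$$\textstyle\int\Lambda(K(\sigma))\simeq\Lambda\big(\int K(\sigma)\big)\simeq\Lambda(\Sigma^{-n}K)\simeq0. \tag{8}$$

**(b) A quadratic approximation.** For an $R$-complex $M$, put
$$S(M)=(M\otimes M)^{hG},\qquad Q(M)=S(M)\times_{(M\otimes M)^{tG}}M .$$
The pullback uses the Tate diagonal $M\to(M\wedge M)^{tG}\to(M\otimes M)^{tG}$. On suspension spectra, the Tate diagonal is induced by the diagonal of spaces [NS]. So there is a natural map $\Sigma^\infty\Omega^\infty M\to Q(M)$.

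If $M$ is $c$-connective, the fibre of this map is $n$-connective. Indeed, with $\wedge$ in place of $\otimes$, the map is the second Goodwillie approximation of $\Sigma^\infty\Omega^\infty$. The layers of that tower are $(M^{\wedge r})_{h\Sigma_r}$, so the fibre of the second approximation is $3c$-connective [Go, Ku]. Replacing $\wedge$ by $\otimes$ contributes the fibre of
$$(M\wedge M)_{hG}\to(M\otimes M)_{hG}.$$
This fibre is $(2c+2)$-connective, because the fibre of $R\wedge R\to R$ is $2$-connective. Now apply (1).

Next suppose that $M$ has an augmentation $e\colon M\to R$. Let $Y(M)$ be the fibre of $\Omega^\infty M\to\Omega^\infty R$ over $1$. Let $Q'(M)$ be the equalizer of the projection $Q(M)\to M$ and the composite
$$Q(M)\to M\otimes M\xrightarrow{1\otimes e}M.$$
The diagonal of $Y(M)$ and its counit identity give natural maps
$$\Sigma^\infty_+Y(M)\longrightarrow Q'(M)\longrightarrow S(M).$$
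For each of these three functors, take the fibre of the map from its value at $M$ to its value at $R$, and denote this fibre by a bar. Write $M_0=\mathrm{fib}(e)$, and suppose it is $c$-connective. We make two observations.

*First, $\overline{\Sigma^\infty_+Y}(M)\to\overline{Q'}(M)$ has $n$-connective fibre.* To check this, choose a splitting $M\simeq R\oplus M_0$. Then $\overline Q(M)\simeq M_0\oplus Q(M_0)$, where the first summand is the cross term. The difference of the two maps defining $Q'$ is an equivalence from this summand to $M_0$. So projection gives $\overline{Q'}(M)\simeq Q(M_0)$. By naturality, the map in question becomes $\Sigma^\infty\Omega^\infty M_0\to Q(M_0)$, which was treated above.

*Second, the fibre of $\overline{Q'}(M)\to\overline S(M)$ is naturally an extension of two exact functors of $M_0$.* They are $\Sigma^{-1}M_0$ and $\mathrm{fib}\big(M_0\to(M_0\otimes M_0)^{tG}\big)$. This follows from the definitions and the exactness of $M\mapsto(M\otimes M)^{tG}$, and needs no splitting.

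**(c) A stable fundamental class.** Apply these observations to $M=P(\sigma)$, and use (8). We find that the total fibre of the square
$$\begin{array}{ccc}
\int\Sigma^\infty_+Y(\sigma)&\longrightarrow&\int S(P(\sigma))\\
\downarrow&&\downarrow\\
\int\mathbb S&\longrightarrow&\int S(R)
\end{array}$$
is $0$-connective.

By (6), the upper right corner is $\Sigma^{-n}(P\boxtimes P)^{hG}$. So the symmetric structure of $P$ defines a class in its $\pi_0$. Since $H_j(W;R)=0$ for $j>n$, forgetting the $G$-action gives an isomorphism $\pi_0\int S(R)\cong H_n(W;R)$. In this group, both $\rho$ and the symmetric structure of $P$ map to $[W]$.

These two classes therefore have a common lift $\rho'\in\pi_0\int\Sigma^\infty_+Y(\sigma)$. Its Hurewicz image $y\in H_n(Y;R)$ satisfies $(\alpha\otimes\alpha)\Delta y=\phi_P$.

**(d) From a stable class to a section.** Since each $Y(\sigma)$ is simply connected, $q$ induces an isomorphism on $\pi_1$. The natural map
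$$\mathrm{fib}(\Sigma^\infty_+Y(\sigma)\to\mathbb S)\longrightarrow K(\sigma)$$
has $R$-local, $2c$-connective fibre. Take colimits over the universal cover of the poset, and use that $K$ is globally contractible. It follows that the fibre of $\Sigma^\infty_+\widetilde Y\to\Sigma^\infty_+\widetilde W$ is $R$-local and $2c$-connective. Hence $q$ is $2c$-connected, and its homotopy fibre $\Phi$ is $R$-local and $(2c-1)$-connected.

The spectrum $\int\Sigma^\infty_+Y(\sigma)$ is the Thom spectrum of $q^*\nu$. By (7), $\rho'$ is therefore a section of the fibrewise $R$-localization of $\Sigma^\infty_+\Phi$, lying over the section $1$.

The obstructions to lifting it to a homotopy section of $q$ have coefficients in the homotopy groups of the fibre of $\Phi\to\Omega^\infty\Sigma^\infty\Phi$. These groups are $R$-modules. By Freudenthal's theorem they vanish below degree $4c-1$. So the obstructions lie in cohomological degrees $\ge4c>n$, and vanish.

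We obtain a homotopy section $s$ with $s_*\rho=\rho'$. In particular $s_*[W]=y$. ∎

### Step 3. Making the section locally highly connected

We first replace $Y$ by a finite complex. Rescale the cells of $K$ by units of $R$ so that the differential of $P$ is integral. For a positive integer $b\in R^\times$, the lattice $C_{\mathbb Z}\oplus b^{-1}K_{\mathbb Z}$ defines subspaces $Y_b(\sigma)\subset Y(\sigma)$. These are simply connected, have finitely generated homotopy groups, and have $R$-localization $Y(\sigma)$.

Their union over $b$ is weakly equivalent to $Y(\sigma)$. So $s$ factors up to homotopy through $\operatorname{hocolim}Y_b(\sigma)$ for some $b$.

By descending induction on $\sigma$, attaching finitely many cells each time, choose a diagram of finite simplicial sets $Y'(\sigma)$ with natural $(m+1)$-connected maps to $Y_b(\sigma)$. Then $Y'=\operatorname{hocolim}Y'(\sigma)$ is a compact polyhedron, and $s$ lifts to it up to homotopy. The projection $q'\colon Y'\to W$ is $UV^1$, since its fibres are the simply connected polyhedra $Y'(\sigma)$.

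By Lemma 3.2, the map $s\colon W\to Y'$ is an isomorphism on $\pi_1$, and
$$H_j(\widetilde Y',\widetilde W;R)=0\qquad\text{for } j\le2c-1.$$
In this range, the first nonzero relative homotopy group is a finitely generated $\mathbb Z\pi$-module that vanishes on tensoring with $R$. By (1), finitely many applications of Lemma 2.2 make $s$ into a $(c+2)$-connected map. For $R=\mathbb Z$ none are needed.

The new cells have dimension at most $c+3\le n$. So the enlarged source is homotopy equivalent to a finite complex of dimension $<m/2$. Thicken this complex to an $m$-manifold $W'$. The $R$-equivalence $\iota\colon W\to W'$ shows that $W'$ is a stage.

By the Bestvina–Walsh theorem, we may take the extension $s'\colon W'\to Y'$ of $s$ to be $UV^{c+1}$. Put
$$f=q's',\qquad a=\alpha\circ s'_\#,$$
where $s'_\#$ is a cellular approximation and $\alpha$ is pulled back to $Y'$. The map $f$ is $UV^1$, and $f\iota\simeq\mathrm{id}$. Property 1 is clear. Property 2 follows from Lemma 3.2 and the naturality of diagonal approximations, because every chain in $P\boxtimes P$ is $\varepsilon$-small.

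For property 3, consider the two factors of $a$.

* The map $s'^{-1}(U)\to U$ is $(c+2)$-connected for every open $U\subset Y'$.
* The map $H_j(Y'_\sigma;R)\to H_j(P(\sigma))$ is an isomorphism for $j\le c+1$ and onto for $j=c+2$. Indeed, in positive degrees $\alpha$ is left inverse to the Hurewicz map of $Y(\sigma)$. That Hurewicz map is onto in positive degrees $\le c+1$, because $Y(\sigma)$ is $(c-1)$-connected and $c\ge2$.

Thus, in the cone of either factor, a cycle of degree $\le c+2$ with small support bounds a chain with small support. Induction on the degree gives a small contraction of each cone in degrees $\le c+2$. Both cones are therefore $\ge c+3$, and so $F\ge c+2=l+1$. This proves Proposition 3.1. ∎

## 4. Refining a model

**Proposition 4.1.**

(a) *Every stage $W'$ has a $\delta$-model for every $\delta>0$.*

(b) *In the situation of Proposition 3.1, for every $\delta>0$ there is a $\delta$-model $u'\colon P'\to C'$ on $W'$ such that $au'\colon f_*P'\to P$ is an $\varepsilon$-small equivalence over $W$. The bound on its radius is independent of $f$ and $\delta$.*

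We prove the two parts together. In case (a), *coarse* means "after assembly". In case (b), it means "$\varepsilon$-small over $W$ after applying $f_*$". In case (b) we take $\delta$ so small that $\delta$-small data over $W'$ have radius $\le\varepsilon$ over $W$. Since $\delta$ is arbitrary, it suffices to produce a $\delta$-small model.

**Lemma 4.2.** *Let $(E,\psi)$ be a $\delta$-small quadratic complex over $W'$ with cells only in degrees $\le l$. Let $(g\colon E\to T,\chi)$ be coarse surgery data, where $T$ has cells only in degrees $l$ and $l+1$. Then there are $\delta$-small surgery data $(\hat g\colon E\to\hat T,\hat\chi)$, with $\hat T$ in degrees $l,\dots,k+2$, and a coarse equivalence $t\colon\hat T\to T$ such that $t\hat g=g$ and $t_*\hat\chi=\chi$.*

*Proof.* Consider case (b) first. Lift the positions of the cells of $T$ to $W'$. For each $l$-cell $e$ of $T$ we shall build a finite contractible complex $A_e$ with a map to $W'$, whose image in $W$ stays near $e$. We then put
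$$\hat T=T_{l+1}\oplus\bigoplus_e\Sigma^lC(A_e).$$
The map $t$ will be the identity on $T_{l+1}$ and the augmentation on each $C(A_e)$.

We begin with the vertices. Whenever $e$ occurs in $g(x)$ for a cell $x$ of $E$, or in $dx$ for an $(l+1)$-cell $x$ of $T$, give $A_e$ a vertex at the position of $x$. Substitute this vertex for that occurrence of $e$. This defines $\hat g$ and the differential on $T_{l+1}$. For degree reasons, $\hat g$ is a chain map.

Since $n+1\le2l+1$, each term of $\chi$ contains at most one $(l+1)$-cell. Replace the $l$-cells of the term by new vertices, placed so that its two factors have the same position. This defines a $\delta$-small lift $\hat\chi$ of $\chi$.

The error $z=\hat g_*\psi-d\hat\chi$ lies in $\mathrm{Quad}(\hat T)_n$. This group is zero if $n$ is odd. If $n$ is even, it is $\hat T_l\otimes\hat T_l$. In that case $z$ is $\delta$-small and $t_*z=0$, so $z$ is a linear combination of differences
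$$x\otimes x'-y\otimes y',\qquad x,y\in A_e,\quad x',y'\in A_{e'},$$
in which both tensors are $\delta$-small.

The preimage under $f$ of a contractible open set is connected and simply connected. So we can add to $A_e$ a finely subdivided arc from $x$ to $y$ whose image in $W$ stays near $e$. Add to $A_{e'}$ a parallel arc from $x'$ to $y'$. Moving the two factors alternately along these arcs gives a $\delta$-small chain whose boundary is the displayed difference. This chain is killed by $t_*$. Adding such chains to $\hat\chi$ makes $z=0$.

Finally, join the components of each $A_e$ by arcs. For odd $n$, do this so that $A_e$ is a tree. For even $n$, also attach discs along a basis of the free group $\pi_1A_e$, mapping them into the preimage of a small contractible set. Subdivide the new cells finely.

Now each $A_e$ is contractible, and $\hat T$ has cells only in degrees $l,\dots,k+2$. The kernel of the degreewise split surjection $t$ is a sum of contractible complexes, each with small support in $W$. Hence $t$ is a coarse equivalence.

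In case (a), make the same construction equivariantly in the universal cover of $W'$, which is connected and simply connected. ∎

*Proof of Proposition 4.1.* Let $D=\partial C'$.

**The boundary splits.** In case (b), property 2 of Proposition 3.1 gives a section $\phi_{C'}a^\vee\phi_P^{-1}$ of $a$. It yields a coarse splitting $C'\simeq P\oplus F$ in which $\phi_{C'}=\phi_P\oplus\phi_F$. Since $F\ge l+1$ and $F^\vee\le k-1$, the map $\phi_F$ is null. So, coarsely,
$$D\simeq D^+\oplus D^-,\qquad D^+=\Sigma^{-1}F\ge l,\qquad D^-=F^\vee\le k-1.$$
The composite $F\to C'\to\Sigma D$ is the inclusion of $\Sigma D^+$. In case (a), $D$ is coarsely contractible, and we put $D^\pm=0$.

For a filling $E$, put $K=E^\vee$, and let $J$ be the coarse cone of $D^+\to K$. There are coarse triangles
$$D^+\to K\xrightarrow{p}J\to\Sigma D^+,\qquad D^-\to J\xrightarrow{i}E\to\Sigma D^-, \tag{9}$$
with $\phi_E=ip$.

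It suffices to find a $\delta$-small filling $E\le k+1$ with $J\simeq0$. For then $K$ is coarsely equivalent to $D^+$, so it is globally contractible and $E$ gives a model $u'\colon P'\to C'$. In case (b), the composite $F\to C'\to\Sigma K$ is then a coarse equivalence. By (5), so is $au'$.

**The complex $J$ is Poincaré.** Start with a filling $(E,\psi)$ from Lemma 2.1. Then $E\le l$ and $K\ge k$, so $J\ge k$. Hence $D^-\to J$ is null, and $i$ has a retraction $r$. Thus
$$E\simeq J\oplus\Sigma D^-\qquad\text{and}\qquad J\le l.$$
It follows that $J\to\Sigma D^+$ is null, so $p$ is split surjective.

Self-adjointness gives $\phi_E=p^\vee i^\vee$, and hence $\phi_Er^\vee i^\vee=\phi_E$. Therefore
$$(r\phi_Er^\vee)\,i^\vee=r\phi_E=p.$$
So the self-adjoint map $r\phi_Er^\vee$ is split surjective, and hence an equivalence. That is, $(J,r_*\psi)$ is a coarse quadratic Poincaré complex.

**We may assume that $J$ is null-cobordant.** In case (a), this is part of Lemma 2.1.

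In case (b), represent $J$ in degrees $k$ and $k+1$. By the squeezing theorem, it is coarsely cobordant to a complex $J_0$ over $W$ of arbitrarily small radius. Push $J_0$ forward along the homotopy section $\iota$. If its radius is small enough, then $\iota_*J_0$ is $\delta$-small, and $J_0$ keeps radius $\le\varepsilon$ throughout a homotopy $\mathrm{id}\simeq f\iota$.

Subdividing this homotopy gives a chain of isomorphisms of radius $\le\varepsilon$ from $J_0$ to $f_*\iota_*J_0$. So $f_*\iota_*J_0$ is coarsely cobordant to $J$. Perform surgery to the middle dimension on $\iota_*J_0$, and add the negative of the result to $E$. This gives a new filling $E\le l$, with a splitting as above, whose complex $J$ is coarsely null-cobordant.

**The final surgery.** Choose a coarse null-cobordism $(j\colon J\to T,\chi)$. By surgery to the middle dimension, we may assume $T/J\le k+1$. Then $T\ge l$ by duality, and $T\le k+1$ because $J\le l$. So we may take $T$ to have cells only in degrees $l$ and $l+1$.

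Apply Lemma 4.2 to $(jr,\chi)$, and let $E'$ be the effect of the resulting $\delta$-small surgery. It is a filling, and (2) gives $E'\le k+1$.

Coarsely, $N=\mathrm{fib}(jr)$ splits as $\mathrm{fib}(j)\oplus\Sigma D^-$. The component $T^\vee\to\mathrm{fib}(j)$ of the map in (2) is an equivalence, because $(j,\chi)$ is a null-cobordism. Hence $\Sigma D^-\to N\to E'$ is an equivalence. By (3), its composite with $E'\to\Sigma D^-$ is the identity.

Thus $E'\to\Sigma D^-$ is an equivalence. By (9), the complex $J$ associated with $E'$ is contractible, as required. ∎

## 5. Proof of Theorem A

### The tower

Let $W_0$ be a regular neighbourhood of $X$ in $\mathbb R^m$. Suppose that $W_i\to\dots\to W_0$ has been constructed. Choose $\varepsilon_i$ so small that all $\varepsilon_i$-small data over $W_i$ have radius at most $2^{-i}$ when measured in any $W_h$ with $h\le i$.

Proposition 4.1 gives an $\varepsilon_i$-model $P^{(i)}\to C^{(i)}$ on $W_i$. We use part (a) if $i=0$ and part (b) otherwise. Proposition 3.1 then gives $f_i\colon W_{i+1}\to W_i$. We obtain a tower
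$$\cdots\to P^{(i+1)}\xrightarrow{u}C^{(i+1)}\xrightarrow{a}P^{(i)}\xrightarrow{u}C^{(i)}\to\cdots$$
in which $ua$ approximates $f_i$ and $au$ is an equivalence. Summing the radii gives the following statement.

$(*)$ *For $r\ge i\ge h$, the map $P^{(r)}\to P^{(i)}$ is an equivalence of radius $O(2^{-i})$ over $W_h$, uniformly in $r$.*

Let $Z=\varprojlim W_i$, with projections $p_i$. It is a compact metrizable space of dimension at most $m$. For $U\subset W_h$, write $Z_U=p_h^{-1}(U)$. The sets $Z_U$ with $U$ open form a basis of the topology.

### Fundamental group and global cohomology

Each $f_i$ is $UV^1$. Lift a map of a $2$-complex successively up the tower, relative to a given lift on a subcomplex, with rapidly decreasing errors. In the limit, this shows that $p_h$ has the same approximate lifting property.

Hence $Z_U\to U$ is bijective on $\pi_0$ and $\pi_1$ for every open $U$. So $Z$ is connected and locally $1$-connected, with fundamental group $\pi_1X$. Each $f_i$ is an $R$-equivalence, so continuity of Čech cohomology shows that $p_0$ is an $R$-equivalence.

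The compatible classes $[W_i]$ define $\mathrm{ev}\colon H^n(Z;R)\to R$.

### Local cohomology

Fix $z=(z_i)\in Z$ and an open neighbourhood $U\subset W_h$ of $z_h$. Choose $i\ge h$ so that $2^{-i}$ is much smaller than the distance from $z_h$ to $W_h-U$. Below, "near $z$" means supported within $O(2^{-i})$ of $z_h$, measured in $W_h$. Everything near $z$ lies over a fixed compact subset of $U$.

Choose a contractible open neighbourhood $V\subset W_{i+1}$ of $z_{i+1}$ whose image in $W_h$ has diameter less than $2^{-i}$.

*Condition (M2).* Let $\xi\in H_c^{n-j}(Z_V;R)$, and assume $\mathrm{ev}(\xi)=0$ if $j=0$. By continuity, for all large $r$ the class $\xi$ is represented by a cocycle $x$ on $C^{(r)}$, supported over a fixed compact subset of $V$. Consider the $j$-cycle
$$y=\phi_{P^{(r)}}u^\vee x\ \in\ P^{(r)}.$$
Its image in $C^{(r)}$ represents $x\cap[W_r]$, and lies over $V$ for large $r$. Since $V$ is contractible, the image of $y$ in $C^{(i+1)}$ bounds near $z$. For $j=0$, this uses $\mathrm{ev}(\xi)=0$.

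Hence the image of $y$ in $P^{(i)}$ bounds near $z$. By $(*)$, so does $y$. By controlled Poincaré duality for $P^{(r)}$, the cocycle $u^\vee x$ is the coboundary of a cochain near $z$. The same is then true of $a^\vee u^\vee x$, which represents $\xi$ on $C^{(r+1)}$. Thus $\xi$ vanishes in $H_c^{n-j}(Z_U;R)$.

*Condition (M1).* For large $r$, a vertex next to $z_r$ is a $0$-cycle $y$ of $P^{(r)}$ with augmentation $1$. The cocycle $a^\vee\phi_{P^{(r)}}^{-1}y$ on $C^{(r+1)}$ is supported near $z$. By properties 1 and 2 of Proposition 3.1, it evaluates to $1$ on $[W_{r+1}]$.

So $Z$ is a closed oriented $R$-homology $n$-manifold.

### Local contractibility over $\mathbb Z$

Let $R=\mathbb Z$. A cohomology class on $Z_{\overline U}$ is represented, for large $r$, by a cochain on $C^{(r)}$ that is a cocycle over $\overline U$. By $(*)$, its pullback to $P^{(r)}$ is cohomologous, near $z$, to a local cocycle pulled back from $P^{(i)}$. That pullback factors through $C^{(i+1)}$. So the restriction of the class to $Z_V$ comes from the contractible set $V$.

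Thus $Z$ is cohomologically locally connected in all degrees. By universal coefficients, it is also homologically locally connected in the Čech sense.

By the local Hurewicz theorem [H], a locally $1$-connected compactum with this property is locally $r$-connected for all $r$. Being finite-dimensional, $Z$ is therefore an ANR. Whitehead's theorem now shows that the $\mathbb Z$-equivalence $Z\to W_0\simeq X$ is a homotopy equivalence. ∎

## 6. Proofs of the corollaries

*Proof of Corollary B.* Since $\Gamma$ is torsion-free and $R$ is a principal ideal domain, the Farrell–Jones conjectures give [Lü]:

* $\widetilde K_0(R\Gamma)=0$, and $K_j(R\Gamma)=0$ for $j<0$;
* the assembly map $H_*(B\Gamma;\mathbb L(R))\to L_*(R\Gamma)$ is an isomorphism.

The first statement allows us to use the free decoration in the second.

We first build a finite complex with $R$-acyclic universal cover. Start with a finite presentation complex of $\Gamma$. Suppose we have a finite $j$-complex whose universal cover is $R$-acyclic below degree $j$. The $j$-th $R$-homology of that cover is finitely generated, because $\Gamma$ is of type $FP$ over $R$. By the localized Hurewicz theorem it equals $\pi_j\otimes R$. So it can be killed by finitely many $(j+1)$-cells.

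For $j=n$ this module is projective, and hence stably free. Wedge on $n$-spheres to make it free, and attach cells along unit multiples of a basis. We obtain a finite complex $X_0$ with fundamental group $\Gamma$ and $R$-acyclic universal cover. It is an $R$-Poincaré complex.

Every element of a higher homotopy group of such a complex is killed by an integer invertible in $R$. Apply Lemma 2.2 to the map to $B\Gamma$, killing one element at a time in a diagonal enumeration. This gives $R$-equivalences of finite complexes $X_0\subset X_1\subset\cdots$ whose union is a $B\Gamma$.

By (4), $\varinjlim\mathcal S_n(X_i;R)=0$. Naturality of the obstruction gives $\bar s_R(X_i)=0$ for some $i$. Apply Theorem A to this $X_i$.

Taking coefficients in the module $\mathrm{Map}(\Gamma,R)$ shows that the universal cover of $Z$ has the $R$-cohomology of a point. If $R=\mathbb Z$, then $X_i$ is aspherical, and hence so is $Z$. ∎

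*Proof of Corollary C.* The Main Theorem of [HLWW] provides simply connected Poincaré complexes of dimension at least $14$ with vanishing periodic total surgery obstruction, whose Spivak fibrations have no euclidean reduction. By Theorem A, they are homotopy equivalent to closed ANR homology manifolds.

By [HLWW, §3], when this obstruction vanishes, a euclidean reduction exists if and only if there is a degree one map from a closed oriented topological manifold. This gives the remaining assertion. ∎
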